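\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{thmintro}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem*{thm*}{Theorem}
\newtheorem*{question*}{Questions}
\newtheorem*{warn}{Warning}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\AF}{\mathcal{AF}}
\newcommand{\AL}{\mathcal{AL}}
\newcommand{\BC}{\mathcal{BC}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\Mk}{\mathcal{M}}
\newcommand{\Lie}{\mathcal{L}}
\newcommand{\dvol}{\mathrm{dvol}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\Homeo}{\mathrm{Homeo}}
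\newcommand{\Ker}{\underline{\ker}}

\title{Orbit equivalence and Liouville pairs in dimension three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Massoni proved that the space of Anosov flows on a closed three-manifold is homotopy equivalent to the space of Anosov Liouville pairs. We extend this correspondence to orbit equivalences and to linear Liouville pairs, and we determine the common homotopy type. Two Anosov flows, transitive or not, are homotopic through Anosov flows exactly when they are related by an orbit equivalence isotopic to the identity. A component is homotopy equivalent to a circle if its flows are skew $\R$-covered, and is contractible otherwise. The main step is to smooth an orbit equivalence so that the straight segment between two Liouville pairs consists of Liouville pairs. This answers questions of Massoni and of Bowden--Massoni.
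\end{abstract}

\tableofcontents

\section{Introduction}

We fix a closed, connected, oriented three-manifold $M$ with an auxiliary Riemannian metric. Flows are smooth and are taken up to positive time change, so we generate them by unit vector fields. Anosov flows are \textbf{oriented}: the bundles $E^s$ and $E^u$ come with orientations for which $\langle X\rangle\oplus E^s\oplus E^u$ is positively oriented. An \textbf{orbit equivalence} is a homeomorphism taking oriented orbits to oriented orbits. It then matches the weak foliations, and we require it to respect their coorientations. Transitivity is never assumed.

\medskip

Mitsumatsu~\cite{Mit} and Eliashberg--Thurston~\cite{ET} observed that an Anosov flow is tangent to a bi-contact structure, and Hozoori~\cite{Hoz1} characterized Anosov flows by a Liouville condition on a pair of contact forms. This condition comes in two versions. A pair of contact forms $(\alpha_-,\alpha_+)$ is an \textbf{Anosov Liouville pair} (AL pair) if both forms
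$$\pm e^{-s}\alpha_-+e^s\alpha_+$$
are positively oriented Liouville forms on $\R_s\times M$. It is a \textbf{linear Anosov Liouville pair} ($\ell$AL pair) if the same holds for $\pm(1-t)\alpha_-+(1+t)\alpha_+$ on $[-1,1]_t\times M$. Write $\AL$ and $\ell\AL$ for the spaces of such pairs, and $\AF$, $\mathbb P\AF$, $\BC$ for the spaces of Anosov flows, projectively Anosov flows and bi-contact structures. All carry the $\C^\infty$ topology. Intersecting the two contact planes gives maps
$$\mathcal I:\AL\to\AF,\qquad \ell\mathcal I:\ell\AL\to\AF,\qquad \mathbb P\mathcal I:\BC\to\mathbb P\AF.$$
Our starting point is the following result of Massoni.

\begin{thm*}[{\cite[Theorem 2]{Mas}}]
Both $\mathcal I$ and $\mathbb P\mathcal I$ are acyclic Serre fibrations. So is the kernel map $\Ker:\AL\to\Ker(\AL)\subset\BC$, and the inclusion of its image in $\mathbb P\mathcal I^{-1}(\AF)$ is a homotopy equivalence.
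\end{thm*}

\begin{question*}
This theorem leaves three matters open.
\begin{enumerate}
\item What does orbit equivalence mean in terms of AL pairs \cite[Question 1]{Mas}?
\item What is the common homotopy type of $\AL$ and $\AF$?
\item Does the theorem hold for linear pairs (\cite[Remark 5.9]{Mas}, see also~\cite{Mas2})?
\end{enumerate}
\end{question*}

We answer all three. For the first one, we prove

\begin{thmintro}\label{intro:segment}
Let $h$ be an orbit equivalence from an Anosov flow $\Phi$ to an Anosov flow $\Psi$. There exist a diffeomorphism $H$, arbitrarily $\C^0$-close to $h$, and AL pairs $\boldsymbol\alpha$ and $\boldsymbol\beta$ supporting $\Phi$ and $\Psi$, such that
$$(1-t)\,\boldsymbol\alpha+t\,H^*\boldsymbol\beta$$
is both an AL pair and an $\ell$AL pair for every $t\in[0,1]$. In particular, $H_*\Phi$ and $\Psi$ are homotopic through Anosov flows.
\end{thmintro}

The construction works in families and remembers $h$. To express this, let
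$$\Mk_\Phi:=\big\{(\Psi,h)\in\AF\times\Homeo^+(M) : h\text{ is an orbit equivalence from }\Phi\text{ to }\Psi\big\}$$
be the space of \textbf{marked} Anosov flows.

\begin{thmintro}\label{intro:marked}
For every Anosov flow $\Phi$, both maps
$$\Diff^+(M)\longrightarrow\Mk_\Phi\longrightarrow\Homeo^+(M),\qquad f\mapsto(f_*\Phi,f),\quad(\Psi,h)\mapsto h,$$
are weak homotopy equivalences.
\end{thmintro}

A separate argument settles the third question.

\begin{thmintro}\label{intro:linear}
The maps $\ell\mathcal I:\ell\AL\to\AF$ and $\Ker:\ell\AL\to\Ker(\ell\AL)$ are acyclic Serre fibrations, and the inclusion $\Ker(\ell\AL)\subset\mathbb P\mathcal I^{-1}(\AF)$ is a homotopy equivalence.
\end{thmintro}

An Anosov flow is \textbf{skew $\R$-covered} if its weak foliations, lifted to the universal cover, have leaf space $\R$, and it is not orbit equivalent to a suspension. Our main result is the following.

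\begin{thmintro}\label{intro:main}
Let $\mathcal X$ be any of the spaces $\AL$, $\ell\AL$, $\AF$.
\begin{enumerate}
\item Two points of $\mathcal X$ lie in the same path component if and only if their flows are related by an orbit equivalence isotopic to the identity.
\item A path component of $\mathcal X$ is homotopy equivalent to $S^1$ if its flows are skew $\R$-covered, and is contractible otherwise.
\end{enumerate}
\end{thmintro}

Two recent papers come closest to these statements. Bowden and Massoni~\cite{BM} approximate an orbit equivalence by diffeomorphisms which almost match the weak bundles. They deduce that orbit equivalent flows have deformation equivalent Liouville structures, and are deformation equivalent through \emph{projectively} Anosov flows. Bowden and Colin~\cite{BC} prove a converse to the latter statement on hyperbolic manifolds. Theorem~\ref{intro:segment} answers \cite[Question 2]{BM}, which asks for a deformation through Anosov flows.

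Gu and Shi~\cite[Theorem B]{GS} prove Theorem~\ref{intro:main}(1) for \emph{transitive} flows, answering a question of Potrie~\cite[Question 1]{Pot} in that case. Their method uses equilibrium states, following the work of Farrell and Gogolev~\cite{FG} on Anosov diffeomorphisms of the torus. Ours uses no ergodic theory, and covers the non-transitive case. Earlier, Matsumoto~\cite{Mat} studied the space of Anosov flows on unit tangent bundles. Concerning Theorem~\ref{intro:linear}, Hozoori~\cite{Hoz2} has a fibration theorem for Liouville interpolation systems, in which the interpolating functions are allowed to vary.

\begin{warn}
It is stated in \cite[Theorem C and Corollary D]{GS} that the component of a transitive flow is homotopy equivalent to $\Diff_0(M)$, hence contractible when $M$ is hyperbolic. Theorem~\ref{intro:main}(2) agrees with this for flows which are not skew $\R$-covered, but \textbf{contradicts it for skew $\R$-covered flows on non-Seifert manifolds}. The extra loop has the one-step-up map as its monodromy, and it permutes the closed orbits non-trivially; see Remark~\ref{rem:loop}. We use no result of~\cite{GS}.
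\end{warn}

The idea behind Theorem~\ref{intro:segment} is that pullback commutes with $d$, so the Liouville conditions along the segment involve only first derivatives of $H$. If $h$ is averaged at scale $\delta$ in charts adapted to the weak foliations, these derivatives are $o(1/\delta)$, while the weak bundles are tilted by only $O(\delta)$. Every error term is controlled by the product of these two quantities.

\section{Anosov Liouville pairs}

\subsection{Preliminary definitions}

We use the basic theory of hyperbolic flows freely; see~\cite{FH}. Let $\Phi=\{\phi^t\}$ be an Anosov flow generated by $X$, and write $N_X=TM/\langle X\rangle=\overline E^s\oplus\overline E^u$. The symbol $\star$ stands for $s$ or $u$.

A \textbf{defining pair} for $\Phi$ is a pair of $\C^1$ one-forms $(\alpha_s,\alpha_u)$, with $\alpha_\star$ positive on $E^\star$, such that
$$\ker\alpha_s=E^{wu},\qquad\ker\alpha_u=E^{ws},\qquad\Lie_X\alpha_\star=r_\star\alpha_\star,\qquad r_s<0<r_u.$$
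Defining pairs exist \cite[Lemmas 3.4 and 3.5]{Mas}, and they form a convex set. Since $\alpha_\star\wedge d\alpha_\star=0$, there are continuous one-forms $\zeta_\star$ with
\begin{equation}\label{eq:zeta}
d\alpha_s=-\zeta_s\wedge\alpha_s,\qquad d\alpha_u=\zeta_u\wedge\alpha_u,\qquad\zeta_\star(X)=|r_\star|>0.
\end{equation}
We take $\zeta_s=\iota_{Z_s}d\alpha_s$ and $\zeta_u=-\iota_{Z_u}d\alpha_u$, where $Z_\star\perp\ker\alpha_\star$ and $\alpha_\star(Z_\star)=1$.

We encode an arbitrary pair of one-forms $(\alpha_-,\alpha_+)$ by the pair $(\gamma_s,\gamma_u)$ such that
$$\alpha_\pm=\gamma_u\mp\gamma_s.$$
The flow supported by an AL or $\ell$AL pair is directed so that $\gamma_s\wedge\gamma_u=\iota_X\dvol$ for a positive volume form, and its bundle $E^\star$ is oriented by $\gamma_\star$. The pair is \textbf{standard} if $(\gamma_s,\gamma_u)$ is a defining pair.

\subsection{The Liouville conditions}

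Given a positive volume form, define functions $Q_{ij}$ by
$$-\gamma_i\wedge d\gamma_j=Q_{ij}\,\dvol,\qquad i,j\in\{s,u\}.$$

\begin{lem}\label{lem:criterion}
The pair $(\alpha_-,\alpha_+)$ is an $\ell$AL pair if and only if
\begin{equation}\label{eq:lin}
|Q_{ss}|<Q_{su}\qquad\text{and}\qquad|Q_{uu}|<Q_{us}.
\end{equation}
It is both an AL pair and an $\ell$AL pair if
\begin{equation}\label{eq:cone}
\max\{|Q_{ss}|,|Q_{uu}|\}<\min\{Q_{su},Q_{us}\}.
\end{equation}
\end{lem}

\begin{proof}
Write $\alpha_\pm\wedge d\alpha_\pm=\pm f_\pm\dvol$ and $\alpha_\mp\wedge d\alpha_\pm=g_\pm\dvol$. By \cite[Lemmas 5.2 and 2.7]{Mas}, the $\ell$AL condition is $|g_\pm|<f_\pm$, and the AL condition is $f_\pm>0$ together with $(g_--g_+)^2<4f_-f_+$. Expanding gives
\begin{align*}
f_++g_+&=2(Q_{us}-Q_{uu}),& f_+-g_+&=2(Q_{su}-Q_{ss}),\\
f_--g_-&=2(Q_{us}+Q_{uu}),& f_-+g_-&=2(Q_{su}+Q_{ss}),
\end{align*}
and $4f_-f_+-(g_--g_+)^2=16\,Q_{su}Q_{us}-4(Q_{ss}+Q_{uu})^2$.
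\end{proof}

Standard pairs satisfy~\eqref{eq:cone}, by~\eqref{eq:zeta}.

\subsection{Families of Anosov flows}\label{sec:families}

The weak bundles of an Anosov flow on $M$ are $\C^1$ \cite[Corollary 1.8]{Has}, and the Anosov splitting depends continuously on the flow in the $\C^0$ topology. We need the following standard complement.

\begin{lem}\label{lem:c1}
The weak bundles depend continuously on $\Psi\in\AF$ in the $\C^1$ topology.
\end{lem}

\begin{proof}
Fix $\Psi_0$, generated by $Y_0$, and identify $N_Y$ with $Y_0^\perp$ for $Y$ near $Y_0$. Let $(e_s,e_u)$ be the frame dual to a defining pair of $\Psi_0$, and write $\overline E^u_\Psi=\langle e_u+\mu_\Psi e_s\rangle$. The time-one map $\psi$ of $\Psi$ acts on slopes by a map $F_\Psi(m,\mu)$, which varies continuously in $\C^1(M\times[-1,1])$. We have $F_{\Psi_0}(m,\mu)=\mu\,\lambda_s(m)/\lambda_u(m)$, where $\lambda_s<1<\lambda_u$ are the multipliers of $e_s$ and $e_u$. Differentiating $\mu_\Psi\circ\psi=F_\Psi(\cdot,\mu_\Psi)$ gives
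$$d\mu_\Psi=\psi_*\big(\partial_mF_\Psi+\partial_\mu F_\Psi\,d\mu_\Psi\big).$$
Use the continuous metric in which $Y_0$ and the lifts of $e_s,e_u$ to $E^s,E^u$ are orthonormal. At $\Psi_0$ we have $|\partial_\mu F|\,\|(d\psi)^{-1}\|=1/\lambda_u<1$ and $\partial_mF(m,0)=0$. Hence $\|d\mu_\Psi\|\le o(1)+k\|d\mu_\Psi\|$ as $\Psi\to\Psi_0$, with $k<1$, so $d\mu_\Psi\to0$. Reversing time treats $\overline E^s$.
\end{proof}

Let $(\Psi_p)_{p\in K}$ be a continuous family in $\AF$ over a finite complex $K$, with generators $Y_p$. The lemma has three consequences.

\emph{Defining pairs.} These can be chosen continuously in $p$ for the $\C^1$ topology. This holds locally in $K$ because $r_s<0<r_u$ is an open condition, and globally by convexity.

\emph{Boxes.} A \textbf{box} is a $\C^1$ chart $(x,y,z)$ in which the generator is $\partial_z$, and $dx$, $dy$ are positive multiples of $\alpha_s$, $\alpha_u$. To obtain one, take first integrals $x,y$ of the two $\C^1$ line fields that the weak bundles cut on a transverse disk, and let $z$ be the flow time from the disk. Near each point of $K\times M$, this gives boxes which are $\C^1$-continuous in $p$. A change of boxes has the local form
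\begin{equation}\label{eq:change}
(x,y,z)\longmapsto\big(u(x),\,v(y),\,z+w(x,y)\big),
\end{equation}
with $u,v,w$ of class $\C^1$ and $u',v'>0$.

\emph{Bounded distortion.} Let $J$ be a strong unstable arc of $\Psi_p$ of length at most $R$, and let $t\ge0$. Then the derivative of $\psi_p^{-t}|_J$ varies along $J$ by a factor at most $C(R)$, independent of $p$ and $t$. Indeed, up to a bounded error, its logarithm is the integral along orbits of the expansion rate of $\overline E^u\subset Y_p^\perp$ in the auxiliary metric. This rate is uniformly Lipschitz by the lemma, and the length of $\psi_p^{-t}J$ decays at a uniform exponential rate.

\section{From orbit equivalences to paths of Liouville pairs and back}

Fix an Anosov flow $\Phi$ generated by $X$. Theorem~\ref{intro:segment} is the case of the next statement in which $K$ is a point.

\begin{thm}\label{thm:segment}
Let $(\Psi_p,h_p)_{p\in K}$ be a continuous family in $\Mk_\Phi$ over a finite complex, and let $\epsilon>0$. There exist an AL pair $\boldsymbol\alpha$ supporting $\Phi$, a continuous family of AL pairs $\boldsymbol\beta_p$ supporting $\Psi_p$, and a continuous family $H_p\in\Diff^+(M)$, such that for all $p\in K$ and $t\in[0,1]$:
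\begin{enumerate}
\item $d_{\C^0}(h_p^{-1}H_p,\id)<\epsilon$;
\item $(1-t)\boldsymbol\alpha+tH_p^*\boldsymbol\beta_p$ satisfies~\eqref{eq:cone};
\item the generator $X_{p,t}$ of the flow supported by this pair satisfies $\|X_{p,t}-X\|_{\C^0}<\epsilon$.
\end{enumerate}
\end{thm}

We usually drop $p$ from the notation. Derivatives are taken along $M$ only, and all objects are jointly continuous on $K\times M$.

\subsection{Regularity of orbit equivalences}

Write $h(\phi^tm)=\psi^{T(t,m)}h(m)$, where $T$ is a continuous cocycle, strictly increasing in $t$. We begin with the usual averaging along orbits. For $\lambda>0$, set
$$h_\lambda(m):=\psi^{\sigma(m)}h(m),\qquad\sigma(m):=\frac1\lambda\int_0^\lambda T(t,m)\,dt.$$
The map $h_\lambda$ sends each orbit bijectively onto the same orbit as $h$ does, with speed $c(m)=T(\lambda,m)/\lambda$. It is therefore an orbit equivalence, and it tends uniformly to $h$ as $\lambda\to0$. We may thus replace $h$ by $h_\lambda$ for one small $\lambda$. In boxes for $\Phi$ and $\Psi$, we then have
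$$h(x,y,z)=\big(h^x(x),\,h^y(y),\,h^z(x,y,z)\big),\qquad\partial_zh^z=c,$$
where $h^x,h^y$ are strictly increasing, and $c$ is continuous and positive.

The next lemma is the classical quasisymmetry of conjugacies between one-dimensional expanding systems. We include the proof because uniformity matters.

\begin{lem}\label{lem:doubling}
Near each point of $K\times M$, for every $L\ge1$ there is $C$ such that
$$|h^x(J)|\le C|h^x(I)|\qquad\text{and}\qquad|h^y(J)|\le C|h^y(I)|$$
for all intervals $I\subset J$ with $|J|\le L|I|$.
\end{lem}

\begin{proof}
We treat $h^y$; for $h^x$, reverse time. In the universal cover, every orbit in a weak-unstable leaf meets each strong unstable leaf of it exactly once. Applying $h$ and sliding along orbits thus gives homeomorphisms between strong unstable leaves
$$h_m:W^u_\Phi(m)\to W^u_\Psi(h(m)),\qquad h_{\phi^tm}\circ\phi^t=\psi^{T(t,m)}\circ h_m.$$
In arclength coordinates, $h_m$ depends continuously on $(p,m)\in K\times M$. The coordinate $y$ of a box is uniformly bi-Lipschitz on local strong unstable leaves. So it suffices to prove the estimate for $h_m$ and arcs $I\subset J\subset W^u_\Phi(m)$ with $m\in J$ and $|J|\le1$.

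Choose $t\ge0$ with $|\phi^tJ|=1$. By bounded distortion, $|\phi^tI|$ is bounded below in terms of $L$. By compactness, the images of $\phi^tI$ and $\phi^tJ$ under $h_{\phi^tm}$ have lengths between two positive constants depending only on $L$. Bounded distortion for $\psi^{-T(t,m)}$ now bounds $|h_m(J)|/|h_m(I)|$.
\end{proof}

\subsection{Smoothing with relative errors}

The symbols $O$, $o$ and $\asymp$ refer to the limit $\delta\to0$, uniformly near a given point of $K\times M$. Here $f\asymp g$ means that $f/g$ lies between two positive constants. In a pair of boxes, put
$$a:=\frac{h^x(x+\delta)-h^x(x-\delta)}{2\delta},\qquad b:=\frac{h^y(y+\delta)-h^y(y-\delta)}{2\delta}.$$
These positive functions can be very large or very small, and they need not be comparable to each other. However, the continuity of $h$ gives
\begin{equation}\label{eq:ab}
\delta a=o(1),\qquad\delta b=o(1).
\end{equation}

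\begin{defn}
Let $H=H_\delta$ be maps from a fixed open subset of $K\times M$ to $M$, defined for small $\delta>0$. Assume that they are $\C^1$ along $M$ and converge locally uniformly to $h$. The family is \textbf{admissible} if near each point there is a pair of boxes in which $H=(H^x,H^y,H^z)$ satisfies
\begin{align}
|H^x-h^x|+|\partial_yH^x|+|\partial_zH^x|&=O(\delta a),&\partial_xH^x&\asymp a,\label{eq:A1}\\
|H^y-h^y|+|\partial_xH^y|+|\partial_zH^y|&=O(\delta b),&\partial_yH^y&\asymp b,\label{eq:A2}\\
|H^z-h^z|+|\partial_zH^z-c|+\delta|dH^z|&=o(1).\label{eq:A3}
\end{align}
\end{defn}

\begin{lem}\label{lem:invariance}
An admissible family satisfies these estimates, locally, in every pair of boxes.
\end{lem}

\begin{proof}
Consider a change~\eqref{eq:change} in the source. It replaces $[x-\delta,x+\delta]$ by another interval containing $x$, of length $\asymp\delta$. Applying Lemma~\ref{lem:doubling} with $J$ the union of the two intervals shows that $a$ changes by a bounded factor. The same holds for $b$. The field $\partial_z$ is unchanged. Each of $\partial_x,\partial_y$ is multiplied by a factor $\asymp1$ and acquires a bounded multiple of $\partial_z$. This preserves the three estimates.

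A change in the target replaces $H$ by $\big(u(H^x),v(H^y),H^z+w(H^x,H^y)\big)$, and similarly for $h$. Each quantity in~\eqref{eq:A1} and~\eqref{eq:A2}, including $a$ and $b$, is multiplied by a factor $\asymp1$. The left side of~\eqref{eq:A3} changes by $O(\delta a+\delta b)$, which is $o(1)$.
\end{proof}

The local model below is a plain average, as in the Beurling--Ahlfors extension of a quasisymmetric map~\cite{BA}.

\begin{lem}\label{lem:exists}
There exists an admissible family on all of $K\times M$.
\end{lem}

\begin{proof}
In a pair of boxes, let $H(m)$ be the average of $h$ over the cube of side $2\delta$ centered at $m$. This map is $\C^1$. Its component $H^x$ depends only on $x$, with $\partial_xH^x=a$ and $|H^x-h^x|\le2\delta a$, and likewise for $H^y$. The derivative $\partial_zH^z$ is the average of $c$. Both $|H^z-h^z|$ and $\delta|dH^z|$ are bounded by a constant times the oscillation of $h^z$ on the cube. So admissible families exist locally.

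Now let $H_1,H_2$ be admissible on an open set covered by one pair of boxes. Let $0\le\chi\le1$ be a cutoff function, smooth along $M$ and independent of $\delta$. In the target box, set $H=(1-\chi)H_1+\chi H_2$. Then
$$dH=(1-\chi)\,dH_1+\chi\,dH_2+(H_2-H_1)\,d\chi.$$
By Lemma~\ref{lem:invariance}, both families satisfy the estimates in these boxes. In particular, the three components of the last term are $O(\delta a)$, $O(\delta b)$ and $o(1)$. Hence $H$ is admissible.

Finally, cover $K\times M$ by finitely many compact sets $W_i$, each contained in the domain $O_i$ of a local model. Suppose that $H_1$ is admissible near $W_1\cup\dots\cup W_{i-1}$. Combine it as above with the local model $H_2$ on $O_i$, using a cutoff which has compact support in $O_i$ and equals $1$ near $W_i$. Keep $H_1$ outside the support of $\chi$, and use $H_2$ in the interior of $\{\chi=1\}$. For small $\delta$, this defines an admissible family near $W_1\cup\dots\cup W_i$. We conclude by induction.
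\end{proof}

\subsection{From orbit equivalences to paths of Liouville pairs}

\begin{proof}[Proof of Theorem~\ref{thm:segment}]
Let $H$ be an admissible family on $K\times M$. Choose defining pairs $(\alpha_s,\alpha_u)$ for $\Phi$ and $(\beta_s,\beta_u)$ for $\Psi_p$, continuously in $p$. Set
$$\gamma^0_\star:=\alpha_\star,\qquad\gamma^1_\star:=H^*\beta_\star,\qquad\gamma^t_\star:=(1-t)\gamma^0_\star+t\gamma^1_\star.$$
As $H$ is only $\C^1$ for now, $d\gamma^1_\star$ denotes the continuous form $H^*d\beta_\star$. Let $\zeta^0_\star$ be the forms~\eqref{eq:zeta} of $(\alpha_s,\alpha_u)$, and let $\zeta^1_\star$ be the pullbacks under $H$ of those of $(\beta_s,\beta_u)$. For $i=0,1$, we have
$$d\gamma^i_s=-\zeta^i_s\wedge\gamma^i_s,\qquad d\gamma^i_u=\zeta^i_u\wedge\gamma^i_u.$$

We work in a pair of boxes, with $\dvol=dx\wedge dy\wedge dz$. The forms $\gamma^1_s$ and $\gamma^1_u$ are positive multiples of $dH^x$ and $dH^y$. By~\eqref{eq:A1} and~\eqref{eq:A2}, there are positive functions $A_i,B_i$, with $A_0\asymp B_0\asymp1$, such that
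\begin{equation}\label{eq:angle}
\gamma^i_s=A_i\big(dx+O(\delta)\big),\qquad\gamma^i_u=B_i\big(dy+O(\delta)\big).
\end{equation}
Admissibility and~\eqref{eq:ab} also give $\|dH\|=o(1/\delta)$ and $dH(\partial_z)=c\,\partial_z+o(1)$. Therefore
\begin{equation}\label{eq:size}
|\zeta^i_\star|=o(1/\delta),\qquad\zeta^i_\star(\partial_z)\asymp1.
\end{equation}
Combining~\eqref{eq:angle} and~\eqref{eq:size}, we obtain for all $i,j\in\{0,1\}$
\begin{align*}
-\gamma^i_s\wedge d\gamma^j_u&=\gamma^i_s\wedge\gamma^j_u\wedge\zeta^j_u=A_iB_j\big(\zeta^j_u(\partial_z)+o(1)\big)\,\dvol,\\
-\gamma^i_u\wedge d\gamma^j_s&=\gamma^j_s\wedge\gamma^i_u\wedge\zeta^j_s=A_jB_i\big(\zeta^j_s(\partial_z)+o(1)\big)\,\dvol.
\end{align*}
Put $A_t=(1-t)A_0+tA_1$ and $B_t=(1-t)B_0+tB_1$. It follows that the pair $(\gamma^t_s,\gamma^t_u)$ satisfies
$$Q_{su}\asymp A_tB_t\asymp Q_{us},$$
uniformly in $t$.

Next, $\gamma^i_s\wedge d\gamma^j_s=\gamma^i_s\wedge\gamma^j_s\wedge\zeta^j_s$. This vanishes for $i=j$. For $i\ne j$ it is $o(A_0A_1)$, because $\gamma^0_s\wedge\gamma^1_s=O(\delta A_0A_1)$. Thus $|Q_{ss}|\le o(1)\,t(1-t)A_0A_1$. Since $A_0\asymp B_0$ and $tA_1\cdot(1-t)B_0\le A_tB_t$, and by the symmetric argument for $Q_{uu}$, we get
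$$Q_{ss}=o(A_tB_t),\qquad Q_{uu}=o(A_tB_t).$$
By compactness, \eqref{eq:cone} holds everywhere, for all $p$ and $t$, once $\delta$ is small.

Formula~\eqref{eq:angle} persists with $t$ in place of $i$. So the oriented line $\ker\gamma^t_s\cap\ker\gamma^t_u$ is $O(\delta)$-close to $\langle X\rangle$, which gives (3). Moreover $\gamma^1_s\wedge\gamma^1_u\wedge\zeta^1_u>0$, and this form is a pullback under $H$. Hence $H$ is an orientation-preserving covering map. It is homotopic to $h$, so it is a diffeomorphism. Property (1) holds for small $\delta$.

Fix such a $\delta$. The strict inequalities just obtained are open for the $\C^1$ topology on $H$, $\alpha_\star$ and $\beta_\star$. We replace $H$ by a smooth $\C^1$-approximation. We replace $\alpha_\star$ and $\beta_\star$ by smooth $\C^1$-approximations which vanish on $X$ and $Y_p$ respectively, obtained by mollifying and then projecting orthogonally. These operations are continuous in $p$, and Lemma~\ref{lem:criterion} finishes the proof.
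\end{proof}

\subsection{From paths to orbit equivalences}\label{sec:back}

Structural stability produces an orbit equivalence along the path just constructed. To compare it with $h$, we use a version of the classical shadowing estimate.

Let $N=X^\perp\cong N_X$. For each $m$, the map $(t,w)\mapsto\exp(w)$, defined for small $w\in N_{\phi^tm}$, is a local diffeomorphism with bounds independent of $m$. We call a continuous map $g:M\to M$ \textbf{$\rho$-small} if there are continuous maps $\sigma:M\to\R$ and $w:M\to N$, its \emph{data}, such that
$$g(m)=\exp(w(m)),\qquad w(m)\in N_{\phi^{\sigma(m)}m},\qquad\|w\|:=\max|w|\le\rho.$$
No bound is imposed on $\sigma$. The inverse function theorem gives $\rho_0>0$ and $C_0\ge1$ with the following property. If $g$ is $\rho_0$-small and $d_{\C^0}(g,g')\le\rho_0$, then $g'$ has data $(\sigma',w')$ with
\begin{equation}\label{eq:perturb}
\|\sigma'-\sigma\|\le C_0\,d_{\C^0}(g,g'),\qquad\|w'\|\le\|w\|+C_0\,d_{\C^0}(g,g').
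\end{equation}

\begin{lem}\label{lem:gap}
After decreasing $\rho_0$, there is $C_1$ with the following property. If $g$ is a $\rho_0$-small orbit equivalence from $\Phi$ to the flow of $X'$, then its data satisfy $\|w\|\le C_1\|X'-X\|_{\C^0}$.
\end{lem}

\begin{proof}
Near the zero section of $N$, there is a unique vector field $\widehat X'$ which projects to multiples of $X$ on the base and satisfies $d\exp(\widehat X')=X'$. It depends linearly on $X'$. The field $\widehat X$ restricts to $X$ on the zero section, and its linearization there induces the flow $d\phi^t$ on $N_X$. View a defining pair as two $\C^1$ functions $\alpha_\star:N\to\R$, linear on the fibers. At a point $v\in N$, we then have
$$\widehat X'\cdot\alpha_\star=r_\star\,\alpha_\star(v)+O\big(|v|^2+\|X'-X\|_{\C^0}\big).$$
The curve $t\mapsto w(\phi^tm)$ lies over the orbit of $m$ and lifts a reparametrized orbit of $X'$. So it is a reparametrized orbit of $\widehat X'$. If $m$ maximizes $|\alpha_\star\circ w|$, the left side therefore vanishes at $v=w(m)$. Since $r_s$ and $r_u$ are bounded away from zero, we obtain
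$$\|w\|\le C\big(\|w\|^2+\|X'-X\|_{\C^0}\big).$$
Take $\rho_0\le1/(2C)$ and $C_1=2C$.
\end{proof}

Let $\G$ be the group of orbit equivalences from $\Phi$ to itself. Let $\G^0$ be the subgroup of those of the form $m\mapsto\phi^{\sigma(m)}m$ with $\sigma$ continuous. We recover a well-known fact.

\begin{cor}\label{cor:trivial}
The subgroup $\G^0$ is open in $\G$ and contractible.
\end{cor}

\begin{proof}
The function $\sigma$ is unique, since non-periodic orbits are dense. By~\eqref{eq:perturb} and Lemma~\ref{lem:gap} with $X'=X$, the subgroup $\G^0$ is open and $\sigma$ depends continuously on $g\in\G^0$. The functions that occur are those for which $t\mapsto t+\sigma(\phi^tm)$ is strictly increasing for every $m$. They form a convex set.
\end{proof}

\section{Spaces of Anosov flows and Liouville pairs}

\subsection{Marked flows}

We use structural stability in the following form \cite[Theorem A.1]{LMM}. For $\Psi$ near $\Psi_0$ in $\AF$, there is an orbit equivalence from $\Psi_0$ to $\Psi$ which depends continuously on $\Psi$ and is the identity at $\Psi_0$. Consequently, $\Mk_\Phi\to\AF$ is a principal $\G$-bundle over a union of components. We also use the theorem of Cerf and Hatcher~\cite{Cer,Hat2} that $\Diff(M)\to\Homeo(M)$ is a weak homotopy equivalence.

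\begin{proof}[Proof of Theorem~\ref{intro:marked}]
We first show that every family $(\Psi_p,h_p)_{p\in K}$ over a finite complex is homotopic to a family coming from $\Diff^+(M)$.

Apply Theorem~\ref{thm:segment} with $(C_0+C_1)\epsilon\le\rho_0$, and let $\Phi_{p,t}$ be the flow of $X_{p,t}$. Then $\Phi_{p,0}=\Phi$ and $\Phi_{p,1}=H_p^*\Psi_p$. Lift this homotopy to $(\Phi_{p,t},g_{p,t})\in\Mk_\Phi$, with $g_{p,0}=\id$.

Every $g_{p,t}$ is $C_1\epsilon$-small. Indeed, this holds at $t=0$. If it holds at $t$ and $d_{\C^0}(g_{p,t},g_{p,t'})\le\epsilon$, then $g_{p,t'}$ is $\rho_0$-small by~\eqref{eq:perturb}, hence $C_1\epsilon$-small by Lemma~\ref{lem:gap}.

The map $k_p:=h_p^{-1}H_p\,g_{p,1}$ lies in $\G$ and is $\epsilon$-close to $g_{p,1}$, so it is $\rho_0$-small. Lemma~\ref{lem:gap} with $X'=X$ shows that $k_p\in\G^0$. By Corollary~\ref{cor:trivial}, our family is homotopic to
$$(\Psi_p,h_pk_p)=(\Psi_p,H_p\,g_{p,1}).$$
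The homotopy $\big((H_p)_*\Phi_{p,t},H_p\,g_{p,t}\big)$ joins the latter to $\big((H_p)_*\Phi,H_p\big)$, as required.

The composite $\Diff^+(M)\to\Mk_\Phi\to\Homeo^+(M)$ is a weak equivalence, and we have shown that the first map is onto on $\pi_0$. So both maps are bijective on $\pi_0$, and the second is onto on all homotopy groups. Consider a sphere in $\Mk_\Phi$ which is null-homotopic in $\Homeo^+(M)$. It is freely homotopic to a sphere coming from $\Diff^+(M)$. That sphere is null-homotopic in $\Homeo^+(M)$, hence in $\Diff^+(M)$. Thus the second map is also injective on homotopy groups, and the theorem follows.
\end{proof}

\subsection{Homotopy type of the components}

Let $\Gamma=\pi_1(M)$, and let $\mathcal E$ be the group of homeomorphisms of the universal cover $\widetilde M\cong\R^3$ which commute with $\Gamma$. Since $M$ carries an Anosov flow, it is irreducible and $\Gamma$ has exponential growth. By geometrization, $M$ is Haken, hyperbolic, or Seifert fibered over a hyperbolic orbifold. In each case, the inclusion of $\Homeo(M)$ into the space of self homotopy equivalences is a weak equivalence; see \cite{Wal,Hat1,Iva}, \cite{Gab} and \cite{MS} respectively. The identity component of the latter space is covered by the contractible space of $\Gamma$-equivariant self-maps of $\widetilde M$. It follows that
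\begin{equation}\label{eq:E}
\mathcal E\text{ is a weakly contractible covering group of }\Homeo_0(M).
\end{equation}

By Barbot and Fenley~\cite{Bar,Fen}, the orbit space $\mathcal O$ of the lift of $\Phi$ is a plane, and $\widetilde M\to\mathcal O$ is a principal $\R$-bundle. Let $\widehat\G\subset\mathcal E$ be the subgroup of lifts of elements of $\G$, and let $Z_\Phi$ be its image in $\Homeo(\mathcal O)$.

If $\Phi$ is skew $\R$-covered, then it is transitive, and $\mathcal O$ is the strip $\{x-1<y<x\}$ with its horizontal and vertical foliations. As $\Phi$ is oriented, the \textbf{one-step-up map} $(x,y)\mapsto(x+1,y+1)$ is induced by an element $\widetilde\eta\in\widehat\G$. See~\cite{Bar,Fen}, or the summary in \cite[Section 2]{BG}.

\begin{prop}\label{prop:center}
If $\Phi$ is skew $\R$-covered, then $Z_\Phi\cong\Z$, generated by the one-step-up map. Otherwise $Z_\Phi$ is trivial.
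\end{prop}

For transitive flows this is due to Barthelm\'e and Gogolev \cite[Theorem 1.1]{BG}, whose proof establishes it in this form, on the orbit space. They remark without proof that transitivity is unnecessary. We prove the non-transitive case in Appendix~\ref{app}.

\begin{proof}[Proof of Theorem~\ref{intro:main}]
The three spaces have the homotopy type of CW complexes, as explained in \cite[Section 4]{Mas}. By Massoni's theorem and Theorem~\ref{intro:linear}, which is proved independently in Section~\ref{sec:linear}, it suffices to treat $\AF$.

(1) A path from $\Phi$ to $\Psi$ lifts to a path in $\Mk_\Phi$ from $(\Phi,\id)$ to some $(\Psi,h)$, and then $h$ is isotopic to the identity. Conversely, if $h$ is isotopic to the identity, then $(\Psi,h)$ and $(\Phi,\id)$ lie in one path component by Theorem~\ref{intro:marked}.

(2) Let $\widehat\Mk$ be the space of pairs $(\Psi,\widetilde h)\in\AF\times\mathcal E$ such that $\widetilde h$ lifts an orbit equivalence from $\Phi$ to $\Psi$. It is the pullback of the covering $\mathcal E\to\Homeo_0(M)$ along the weak equivalence $\Mk_\Phi\to\Homeo^+(M)$. By~\eqref{eq:E}, it is weakly contractible. It is also a principal $\widehat\G$-bundle over the component of $\Phi$. Hence
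$$\pi_k(\AF,\Phi)\cong\pi_{k-1}(\widehat\G)\qquad\text{for all }k\ge1.$$
An element of the kernel of $\widehat\G\to Z_\Phi$ has the form $m\mapsto\phi^{\sigma(m)}m$, with $\sigma$ continuous and $\Gamma$-invariant. So this kernel is a copy of $\G^0$, and it is open and contractible by Corollary~\ref{cor:trivial}. The component of $\Phi$ is therefore a $K(Z_\Phi,1)$, and Proposition~\ref{prop:center} concludes the proof.
\end{proof}

\begin{rem}\label{rem:loop}
The circle can be detected on closed orbits. Let $\Phi$ be skew $\R$-covered on a hyperbolic manifold; such flows exist by~\cite{Fen}. The map $\eta\in\G$ covered by $\widetilde\eta$ is isotopic to the identity. By Theorem~\ref{intro:marked}, there is a path from $(\Phi,\id)$ to $(\Phi,\eta)$ in $\Mk_\Phi$. It projects to a loop of Anosov flows which continues each closed orbit $o$ to $\eta(o)$.

We have $\eta(o)\ne o$. Otherwise $\widetilde\eta(\widetilde o)=\tau\widetilde o$ for a lift $\widetilde o$ and some $\tau\in\Gamma$, and then $\tau^2$ and the stabilizer of $\widetilde o$ would generate $\Z^2$. Pairs consisting of a flow and one of its closed orbits form a covering space of $\AF$. So the loop is essential, although $\Diff_0(M)$ is contractible.
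\end{rem}

\section{Linear Liouville pairs}\label{sec:linear}

The contraction of the fibers of $\mathcal I$ in~\cite{Mas} relies on a symmetry that linear pairs lack. We pass instead to the dual frame, and transport its two vectors along the flow \emph{in opposite directions}.

\subsection{Contractibility of fibers}

Fix $\Phi$. Let $(v_s,v_u)$ be a positively oriented $\C^1$ frame of $N_X$, and let $(\gamma_s,\gamma_u)$ be the dual pair. Normalize the volume form by $\iota_X\dvol=\gamma_s\wedge\gamma_u$. Then $\gamma_i\wedge\Lie_X\gamma_j=Q_{ij}\,\gamma_s\wedge\gamma_u$, which is equivalent to
\begin{equation}\label{eq:frame}
\Lie_Xv_s=Q_{us}v_s+Q_{uu}v_u,\qquad\Lie_Xv_u=-Q_{ss}v_s-Q_{su}v_u.
\end{equation}
Thus~\eqref{eq:lin} says that this linear system is diagonally dominant, a classical criterion for hyperbolicity~\cite{Laz}.

For any two $\C^1$ sections $v_s,v_u$ of $N_X$ and any non-zero covector $\xi$ on a fiber of $N_X$, define
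$$S(t):=\xi\big((\phi^t)^*v_s\big),\qquad U(t):=\xi\big((\phi^t)^*v_u\big).$$
Consider the condition that, for all $\xi$ and at all times,
\begin{equation}\label{eq:block}
|S|\ge|U|\ \Longrightarrow\ S\dot S>0,\qquad\qquad|U|\ge|S|\ \Longrightarrow\ U\dot U<0.
\end{equation}
It forces $(S,U)\ne(0,0)$, so that $(v_s,v_u)$ is a frame. For a positively oriented frame, \eqref{eq:block} is equivalent to~\eqref{eq:lin}. One direction is immediate from~\eqref{eq:frame}, and for the other we choose $\xi$ with $(S,U)=(1,\pm1)$ at $t=0$.

Under~\eqref{eq:block}, the function $S^2-U^2$ has positive derivative at each of its zeros. Therefore
\begin{equation}\label{eq:past}
|U(t_0)|\ge|S(t_0)|\ \Longrightarrow\ |U|\text{ is strictly decreasing on }(-\infty,t_0].
\end{equation}

\begin{lem}\label{lem:shift}
If $(v_s,v_u)$ satisfies~\eqref{eq:block}, then so does
$$(v_s^T,v_u^T):=\big((\phi^T)^*v_s,\,(\phi^{-T})^*v_u\big)$$
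for every $T\ge0$.
\end{lem}

\begin{proof}
The new functions are $S(t+T)$ and $U(t-T)$. Suppose that $|S(t+T)|\ge|U(t-T)|$. If we had $|U(t+T)|>|S(t+T)|$, then~\eqref{eq:past} would give $|U(t-T)|\ge|U(t+T)|>|S(t+T)|$, a contradiction. So $|S|\ge|U|$ at time $t+T$, and $S\dot S>0$ at that time. The second implication follows by reversing time and exchanging $S$ and $U$.
\end{proof}

\begin{thm}\label{thm:fiber}
The space of $\ell$AL pairs supporting $\Phi$ is weakly contractible.
\end{thm}

\begin{proof}
The $\C^1$ such pairs form an open subset of the Banach space of pairs of $\C^1$ forms vanishing on $X$. Smooth pairs form a dense linear subspace of this Banach space. So, as in \cite[Lemma 4.6]{Mas}, we may work with $\C^1$ pairs. Standard pairs form a non-empty convex subset, and it suffices to deform any compact family into it.

Let $e_s$ be the component of $v_s$ in $\overline E^s$, and $e_u$ the component of $v_u$ in $\overline E^u$. These sections are $\C^1$. Take $\xi$ vanishing on $\overline E^u$. Then $U(t)\to0$ as $t\to-\infty$, so~\eqref{eq:past} forces $|S|>|U|$ at all times. Hence $S\dot S>0$. Since $S(0)=\xi(e_s)$, we conclude that $e_s$ never vanishes, and that $\Lie_Xe_s=-r_se_s$ with $r_s<0$. Symmetrically, $\Lie_Xe_u=-r_ue_u$ with $r_u>0$. The same inequalities show that
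$$v_s=e_s+\nu e_u,\qquad v_u=e_u+\mu e_s,\qquad|\mu|<1,\quad|\nu|<1.$$
In particular, $(e_s,e_u)$ has the correct orientations and is dual to a defining pair.

We first deform the family by Lemma~\ref{lem:shift}. With $e_s^T=(\phi^T)^*e_s$ and $e_u^T=(\phi^{-T})^*e_u$, we have $v_s^T=e_s^T+\nu^Te_u^T$ and $v_u^T=e_u^T+\mu^Te_s^T$, where
$$\nu^T=(\nu\circ\phi^T)\exp\Big(-\int_{-T}^Tr_u\circ\phi^t\,dt\Big),\qquad\mu^T=(\mu\circ\phi^{-T})\exp\Big(\int_{-T}^Tr_s\circ\phi^t\,dt\Big).$$
As $T\to\infty$, these two functions and their derivatives along $X$ tend to zero, uniformly over $M$ and over the family. Now consider the frames
$$\big(e_s^T+\theta\nu^Te_u^T,\ e_u^T+\theta\mu^Te_s^T\big),\qquad\theta\in[0,1].$$
In each of them, the matrix of $\Lie_X$ is
$$\mathrm{diag}\big(-r_s\circ\phi^T,\ -r_u\circ\phi^{-T}\big)+o(1),$$
uniformly in $\theta$. The diagonal entries are bounded away from zero, independently of $T$. By~\eqref{eq:frame}, all these frames satisfy~\eqref{eq:lin} once $T$ is large. Decreasing $\theta$ from $1$ to $0$ takes the family to standard pairs.
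\end{proof}

\subsection{Homotopy equivalences}

\begin{proof}[Proof of Theorem~\ref{intro:linear}]
A topological submersion with weakly contractible fibers is an acyclic Serre fibration \cite[Lemma 4.2]{Mas}. The map $\ell\mathcal I$ is onto, and $\ell\AL$ is open among pairs of one-forms. So the local trivializations of \cite[Lemma 4.11]{Mas} show that $\ell\mathcal I$ is a topological submersion, as noted in \cite[Remark 5.9]{Mas}. Theorem~\ref{thm:fiber} then gives the first claim.

For the kernel map, write pairs as $(\alpha_-/\rho_-,\alpha_+/\rho_+)$, where $\alpha_\pm$ have unit norm and $\rho_\pm>0$. This identifies $\ell\AL$ with an open subset of $\BC\times\C^\infty(M,\R_{>0})^2$, and $\Ker$ with the first projection. Hence $\Ker$ is a topological submersion onto its image. Normalize by $\iota_X\dvol=\alpha_-\wedge\alpha_+$, and let $f_\pm,g_\pm$ be the functions of $(\alpha_-,\alpha_+)$ from the proof of Lemma~\ref{lem:criterion}. The $\ell$AL condition for the rescaled pair reads
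$$|g_+\rho_++X\cdot\rho_+|<f_+\rho_-,\qquad|g_-\rho_--X\cdot\rho_-|<f_-\rho_+.$$
This is convex in $(\rho_-,\rho_+)$, so the non-empty fibers are contractible.

Finally, $\ell\mathcal I$ factors as $\ell\AL\to\Ker(\ell\AL)\subset\mathbb P\mathcal I^{-1}(\AF)\to\AF$. The first map, the last map and the composite are weak equivalences, hence so is the inclusion. It is a homotopy equivalence because both spaces are open in $\BC$, and so have the homotopy type of CW complexes.
\end{proof}

\appendix
\section{Self orbit equivalences of non-transitive flows}\label{app}

We prove Proposition~\ref{prop:center} for a non-transitive flow $\Phi$, using the following classical facts.
\begin{itemize}
\item There are finitely many attractors. Each is a nowhere dense union of weak-unstable leaves in which periodic orbits are dense, and its basin is the union of the weak-stable leaves through it. The union of the basins is open and dense \cite{BR,FH}.
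\item A torus transverse to $\Phi$ is incompressible \cite{Bru}.
\item In $\widetilde M$, weak leaves are properly embedded separating planes, each containing at most one lift of a periodic orbit. A weak-stable and a weak-unstable leaf share at most one orbit \cite{Bar,Fen}.
\item If $\Gamma$ is virtually solvable, then a finite cover of $\Phi$ is orbit equivalent to a suspension, so $\Phi$ is transitive \cite{Pla}.
\end{itemize}

\begin{proof}[Proof of Proposition~\ref{prop:center} in the non-transitive case]
Let $\widetilde g\in\widehat\G$ induce $k\in Z_\Phi$. In the first two steps we show that $k$ has finite order, and we freely replace $\widetilde g$ by positive powers.

\emph{Step 1: complementary regions.} Let $\Lambda$ be an attractor with basin $B$. The boundary of a smooth trapping neighborhood of $\Lambda$ is a finite union of transverse tori, and every orbit in $B\setminus\Lambda$ crosses it exactly once. Let $\mathcal U$ be the set of components of the preimage of $B\setminus\Lambda$ in $\widetilde M$. Then $\Gamma$ acts on $\mathcal U$ with finitely many orbits and with stabilizers isomorphic to $\Z^2$.

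After passing to a power, $\widetilde g$ preserves the preimage $\widetilde\Lambda$ of $\Lambda$ and each $\Gamma$-orbit in $\mathcal U$. Let $U\in\mathcal U$ have stabilizer $A$, and write $\widetilde gU=\tau U$ with $\tau\in\Gamma$. Since $\widetilde g$ commutes with $\Gamma$, the element $\tau$ normalizes $A$, and $\widetilde g^nU=\tau^nU$ for all $n$.

Suppose that no positive power of $\tau$ lies in $A$. Then $\langle A,\tau\rangle\cong\Z^2\rtimes\Z$. The corresponding cover of $M$ has non-zero $H_3(\,\cdot\,;\Z/2)$, so it is compact, and $\Gamma$ is virtually solvable. This is excluded. Hence a power of $\widetilde g$ preserves $U$ and all its translates. We may thus assume that $\widetilde g$ preserves every member of $\mathcal U$.

\emph{Step 2: leaves.} Let $L\subset\widetilde\Lambda$ be a weak-unstable leaf, and suppose that $\widetilde gL\ne L$. Take a small ball around a point of $L$ which lies over $B$ and misses $\widetilde gL$. As $\Lambda$ is nowhere dense, the ball meets two regions $U_1,U_2\in\mathcal U$ on opposite sides of $L$. They are connected and miss $\widetilde gL$, so they lie on the same side of $\widetilde gL$. But $U_i=\widetilde gU_i$, so they lie on opposite sides of it. This contradiction shows that $\widetilde gL=L$.

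It follows that $\widetilde g$ preserves each lift of a periodic orbit of $\Lambda$. By density it preserves each orbit in $\widetilde\Lambda$, hence each weak-stable leaf over $B$. Apply this to all attractors, and to all repellers with time reversed. Some power $k^n$ then preserves both leaves through every point of a dense subset of $\mathcal O$. Therefore $k^n=\id$.

\emph{Step 3: torsion.} The original map $k$ is a periodic orientation-preserving homeomorphism of the plane, so it has a fixed point by Brouwer's theorem. On each of the two leaves through a fixed point, $k$ is a periodic increasing homeomorphism of a line, hence the identity. By the local product structure, the fixed set of $k$ is open. It is also closed, so $k=\id$.
\end{proof}

\end{document}
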